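\documentclass{amsproc}
\usepackage{amsmath,amssymb,enumerate}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\H{\mathbb{H}}
\def\S{\mathbb{S}}
\def\E{\mathbb{E}(\kappa,\tau)}
\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\ep{\varepsilon}
\def\zb{\bar z}
\def\Nil{\mathrm{Nil}_3}
\newcommand{\qq}[2]{[\![\,#1,\,#2\,]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Integrability of CMC surfaces in homogeneous three-manifolds]{Integrability of constant mean curvature surfaces in rotationally symmetric homogeneous three-manifolds}
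\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 53A10; Secondary 53C42, 53C43}
\keywords{Constant mean curvature, homogeneous three-manifolds, Hopf problem, Wente tori, loop groups, Weierstrass representation.}

\begin{abstract}
Compact surfaces of constant mean curvature $H$ exist in the homogeneous three-manifold $\E$ only when $4H^2+\kappa>0$. We prove that in this whole range, minimal surfaces of $\S^2\times\R$ excepted, the simply connected $H$-surfaces of $\E$ are in bijection with the simply connected surfaces of mean curvature one in $\R^3$. The bijection turns the Abresch--Rosenberg differential into the Hopf differential. It comes from a global factorization theorem for loops that are unitary only on part of the circle. We deduce a Weierstrass representation, and that all $H$-tori are of finite type. As an application, we extend Wente's counterexample to the Hopf conjecture to $\Nil$, $\H^2\times\R$ and $\widetilde{\mathrm{SL}}(2,\R)$: \emph{these spaces contain infinitely many immersed $H$-tori for every $H$ with $4H^2+\kappa>0$}.
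\end{abstract}

\maketitle

\section{Introduction}

The theory of compact immersed constant mean curvature (CMC) surfaces in $\R^3$ rests on two facts that point in opposite directions.

The first one is rigidity in genus zero: by Hopf's theorem \cite{Ho}, CMC spheres are round. This has little to do with the Euclidean structure. Abresch and Rosenberg \cite{AR1,AR2} extended it to the rotationally symmetric homogeneous spaces $\E$ by means of a new holomorphic quadratic differential, and Meeks, Mira, P\'erez and Ros \cite{MMPR} to all homogeneous three-manifolds. G\'alvez and Mira \cite{GM} showed that it only takes an elliptic equation and a transitive family of solutions. In genus $g\geq1$, their method shows that a compact solution has at most $4g-4$ points of second order contact with the family. It does not tell whether such solutions exist, or how to describe them.

The second fact is abundance in positive genus. Wente \cite{We} found immersed CMC tori, and so answered Hopf's question whether all compact CMC surfaces are spheres. The underlying reason is that the CMC equation of $\R^3$ is an integrable system. All tori are of finite type \cite{PS,Bo}, and all simply connected CMC surfaces are produced from holomorphic data \cite{DPW}. This part of the theory has not followed the first one into the spaces $\E$. There, integrable methods have been developed for the \emph{critical} mean curvature, $4H^2+\kappa=0$ \cite{FM,Da2,DFM,DIK}, and for minimal surfaces in product spaces, see e.g. \cite{HKS}. Neither case contains a compact surface of positive genus.

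In this paper we treat the \emph{supercritical} range $4H^2+\kappa>0$, where all compact CMC surfaces live. We show that the simply connected surfaces in this range are in bijection with the Euclidean ones. The bijection is global, preserves the conformal structure, and identifies the Abresch--Rosenberg differential with the Hopf differential. It yields a Weierstrass representation and a finite type theorem for tori, and it reduces the Abresch--Rosenberg theorem to Hopf's.

The main application concerns Hopf's question in the Heisenberg space $\Nil$, in $\H^2\times\R$ and in $\widetilde{\mathrm{SL}}(2,\R)$. To our knowledge, no compact CMC surface of positive genus was known in any of them. We prove (Theorem \ref{tori}) that they contain infinitely many immersed CMC tori for each value of the mean curvature that the maximum principle allows.

Section 2 contains the general theorem and Section 3 its proof. Section 4 collects its first consequences. The tori are constructed in Section 5.

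\section{The general correspondence theorem}

\subsection{Statement of the result}

For $\kappa,\tau\in\R$, let $\E$ be the simply connected oriented homogeneous three-manifold that fibers, with bundle curvature $\tau$, over the complete simply connected surface of constant curvature $\kappa$; see \cite{Da1}. The fibers are tangent to a unit Killing field $\xi$ with $\overline\nabla_X\xi=\tau X\times\xi$. We allow $\kappa=4\tau^2$, so that $\mathbb{E}(0,0)$ is $\R^3$ with $\xi=(0,0,1)$.

An \emph{$H$-surface} is a conformal immersion $\psi:\Sigma\to\E$ of a Riemann surface, with constant mean curvature $H$ with respect to the unit normal $N$ given by the orientation. Its angle function is $\nu=\langle N,\xi\rangle$. Its Hopf and Abresch--Rosenberg differentials are
$$\Pi=\langle\overline\nabla_{\psi_z}\psi_z,N\rangle\,dz^2,\qquad Q=2(H+i\tau)\Pi-(\kappa-4\tau^2)\langle\psi_z,\xi\rangle^2dz^2 .$$
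Two immersions are \emph{congruent} if they differ by an ambient isometry that preserves both $\xi$ and the orientation. Let $\cM(\Sigma;\kappa,\tau,H)$ be the set of congruence classes of $H$-surfaces $\Sigma\to\E$.

\begin{theorem}\label{main1}
Assume that
\begin{equation}\label{super}
4H^2+\kappa>0,\qquad (H,\tau)\neq(0,0).
\end{equation}
For every simply connected Riemann surface $\Sigma$ with a base point $z_0$ there is a bijection
$$\cM(\Sigma;\kappa,\tau,H)\longrightarrow\cM(\Sigma;0,0,1),\qquad \psi\longmapsto\widehat\psi,$$
with the following properties.
\begin{enumerate}
\item The differential $Q$ of $\psi$ and the Hopf differential $\widehat\Pi$ of $\widehat\psi$ satisfy $Q=2\,\frac{H+i\tau}{H-i\tau}\,\widehat\Pi$.
\item The bijection commutes with composition by local biholomorphisms that preserve base points.
\item The normal of $\psi$ at $z_0$ is vertical if and only if that of $\widehat\psi$ is.
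\item If $\kappa\geq4\tau^2$, the induced metrics satisfy
$$d\widehat s^{\,2}=\tfrac14\big(\sqrt{4H^2+\kappa}+\nu\sqrt{\kappa-4\tau^2}\,\big)^2ds^2 .$$
\end{enumerate}
\end{theorem}

We describe next where the bijection comes from. The constants $\kappa,\tau,H$ enter only through the number $\sigma$ given by
\begin{equation}\label{sigma}
\sigma+1=\frac{4H^2+\kappa}{2(H^2+\tau^2)},\qquad\text{that is,}\qquad \sigma-1=\frac{\kappa-4\tau^2}{2(H^2+\tau^2)}.
\end{equation}
Thus $\sigma>-1$ under \eqref{super}, and $\R^3$ corresponds to $\sigma=1$. Write $2\sigma=m^2+m^{-2}$, with $m\in(0,1]$ if $\sigma\geq1$, and $m=e^{i\varphi_0}$, $0<\varphi_0<\pi/2$, if $\sigma<1$. For $\zeta\in\C^*$ put
$$m_1=\frac{\zeta}{m}-\frac m\zeta,\qquad m_2=m\zeta-\frac1{m\zeta},\qquad k=-m_1m_2=2\sigma-\zeta^2-\zeta^{-2}.$$
For a function or a differential form $f$ that depends on $\zeta$, let $f^*(\zeta)=\overline{f(1/\bar\zeta)}$. Given holomorphic functions $A,B$ on $\C^*$, we write
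$$\qq AB=\begin{pmatrix}A&m_1B\\ m_2B^*&A^*\end{pmatrix}.$$
These matrices multiply like quaternions:
\begin{equation}\label{prod}
\qq AB\,\qq CD=\qq{AC-kBD^*}{AD+BC^*},\quad \det\qq AB=AA^*+kBB^* .
\end{equation}
Let $\cQ_\sigma$ be the real algebra of all $\qq AB$ with $A$ even and $B$ odd. Let $G$ be the group of even holomorphic maps $\C^*\to\mathrm{SL}(2,\C)$, and let $G_\infty$ be the subgroup of those that extend holomorphically to $\zeta=\infty$. Finally, let
$$K_\sigma=G\cap\cQ_\sigma .$$
Each group $K_\sigma$ contains the circle $\mathrm U(1)$ of constant matrices $\qq{e^{it}}0$.

\begin{definition}\label{adm}
A smooth map $g:\Sigma\to G$ is \emph{admissible} if $g^{-1}dg-\zeta^2\Phi\,dz$ is holomorphic at $\zeta=\infty$ for some nowhere zero nilpotent matrix $\Phi$ independent of $\zeta$. In that case we write $g^{-1}g_z=\zeta^2\Phi+U_0+O(\zeta^{-2})$, and define the quadratic differential $q\,dz^2$ of $g$ by
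\begin{equation}\label{defq}
\Phi(\Phi_z+U_0\Phi)=q\,\Phi .
\end{equation}
\end{definition}

Equation \eqref{defq} makes sense. Indeed, locally $2\Phi=ef$ for a column $e$ and a row $f$ with $fe=0$, and then
\begin{equation}\label{defq2}
2q=f(e_z+U_0e).
\end{equation}
Theorem \ref{main1} is a consequence of the following more precise statement.

\begin{theorem}\label{main2}
Assume \eqref{super}, and let $\Sigma$ be simply connected.
\begin{enumerate}
\item The elements of $\cM(\Sigma;\kappa,\tau,H)$ correspond bijectively to the admissible maps $F:\Sigma\to K_\sigma$, taken modulo left multiplication by elements of $K_\sigma$ and right multiplication by maps into $\mathrm U(1)$. Moreover, $Q=-4\,\frac{H+i\tau}{H-i\tau}\,q\,dz^2$.
\item Every $g\in G$ factors as $g=Fb$ with $F\in K_\sigma$ and $b\in G_\infty$. The factor $F$ is unique up to right multiplication by $\mathrm U(1)$. If $g$ depends smoothly on parameters, then $F$ can locally be chosen to do so.
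\end{enumerate}
\end{theorem}

We call the map $F$ in item (1) an \emph{extended frame} of the surface. The surface $\widehat\psi$ is obtained by factoring an extended frame of $\psi$ with respect to $K_1$.

\subsection{Discussion of the result}

Both conditions in \eqref{super} are needed. If $4H^2+\kappa\leq0$ there are no $H$-spheres, so no bijection exists for $\Sigma=\S^2$. If $H=\tau=0$, then $Q$ is the square of a holomorphic form, which is not true of a general Hopf differential.

On the unit circle, the parameter $\zeta$ runs over the family of \emph{sister surfaces} found by Daniel \cite{Da1}. These surfaces lie in different ambient spaces. Our starting observation is that the curvature of the base of these spaces is the Laurent polynomial $k(\zeta)$, so the family extends to $\zeta\in\C^*$. The sister correspondence keeps $\sigma$ fixed, and for $\sigma=1$ it is Lawson's correspondence \cite{La}. Theorem \ref{main1} changes $\sigma$.

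For $\sigma\geq1$ the loops of $K_\sigma$ are unitary on $|\zeta|=1$, and item (2) of Theorem \ref{main2} is the classical Iwasawa decomposition \cite{PrS,Mc}. The new case is $-1<\sigma<1$, which covers $\Nil$, $\H^2\times\R$ and $\widetilde{\mathrm{SL}}(2,\R)$. There $k$ changes sign, and the loops of $K_\sigma$ lie in a conjugate of $\mathrm{SU}(2)$ on part of the circle and in a conjugate of $\mathrm{SU}(1,1)$ where $k<0$. For loops in $\mathrm{SU}(1,1)$ the Iwasawa decomposition is not global. We will see that a unitary arc, however short, makes it global. Such an arc exists exactly when $4H^2+\kappa>0$.

There were earlier signs of integrability. Berdinsky \cite{Be}, building on \cite{BT}, derived a complex sinh-Gordon equation for CMC surfaces in $\Nil$. Dorfmeister, Inoguchi and Kobayashi \cite{DIK} used the associated flat connections to obtain a loop group method in the minimal case. In physics, sigma models on squashed spheres with a Wess--Zumino term are known to have a Lax pair \cite{KOY}. What we add are the real forms $K_\sigma$ that describe the surfaces in all the spaces $\E$, the global factorization, and the solution of the period problem for tori.

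\section{Proof of the general correspondence theorem}

A homothety of $\E$ changes neither $\sigma$ nor $Q$, and preserves the formula in item (4) of Theorem \ref{main1}. So we assume from now on that
\begin{equation}\label{norm}
\zeta_1:=H+i\tau\quad\text{has modulus one.}
\end{equation}
Then $k(\zeta_1)=\kappa$ by \eqref{sigma}.

\medskip
{\bf Step 1:} \emph{The equations of an $H$-surface.} Consider the bundle of positive orthonormal frames $(E_1,E_2,\xi)$ of $\E$. Let $(\omega^1,\omega^2,\vartheta)$ be the dual forms, let $w=\omega^1+i\omega^2$, and let $\varpi$ be the Levi-Civita connection form of the base. Then
\begin{equation}\label{MC}
dw=-i\varpi\wedge w,\qquad d\varpi=-\kappa\,\omega^1\wedge\omega^2,\qquad d\vartheta=-2\tau\,\omega^1\wedge\omega^2 .
\end{equation}
The group of congruences acts simply transitively on this bundle, and \eqref{MC} are its Maurer--Cartan equations. Hence, forms on a simply connected surface that satisfy \eqref{MC} come from a framed map into $\E$, unique up to congruence.

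Write tangent vectors as $X=(X_h,X_3)=(w(X),\vartheta(X))\in\C\times\R$, and put $D=d+i\varpi$. Then
\begin{equation}\label{LC}
\begin{split}
\overline\nabla_XY&=\big(D_XY_h-i\tau(X_3Y_h+Y_3X_h),\ X(Y_3)+\tau\im(\overline{X_h}Y_h)\big),\\
X\times Y&=\big(i(X_3Y_h-Y_3X_h),\ \im(\overline{X_h}Y_h)\big).
\end{split}
\end{equation}

Given complex forms $a\,dz$, $p\,dz$, $r\,d\zb$ and a real $1$-form $\gamma$ on $\Sigma$, we define for $\zeta\in\C^*$
\begin{equation}\label{family}
\begin{gathered}
w_\zeta=\zeta p\,dz+\zeta^{-1}r\,d\zb,\qquad \vartheta_\zeta=\zeta a\,dz+\zeta^{-1}\bar a\,d\zb,\\
i\varpi_\zeta=i\gamma+\zeta^2a\,dz-\zeta^{-2}\bar a\,d\zb .
\end{gathered}
\end{equation}
For a framed map $\psi:\Sigma\to\E$ there are unique $a,p,r,\gamma$ for which the pullbacks of $w,\vartheta,\varpi$ are the forms \eqref{family} at $\zeta=\zeta_1$. The map $\psi$ is a conformal immersion if and only if
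\begin{equation}\label{conf}
a^2+p\bar r=0,\qquad (p,r)\neq(0,0).
\end{equation}
In that case $ds^2=(|p|+|r|)^2|dz|^2$ and $\nu=(|p|-|r|)/(|p|+|r|)$.

Put $j=|p|^2-|r|^2$ and $z=x+iy$, and let $P=\zeta_1p$, $R=\bar\zeta_1r$, $A=\zeta_1a$. Equations \eqref{MC} read
$$D_{\zb}P=D_zR,\qquad d\varpi=-\kappa j\,dx\wedge dy,\qquad \im A_{\zb}=\tau j/2 .$$
By \eqref{LC}, the mean curvature equation $\overline\nabla_{\psi_x}\psi_x+\overline\nabla_{\psi_y}\psi_y=2H\psi_x\times\psi_y$ reads
$$D_{\zb}P+D_zR=2(\zeta_1AR-\bar\zeta_1\bar AP),\qquad \re A_{\zb}=Hj/2 .$$
With $\nabla=d+i\gamma$, these five equations together are equivalent to
\begin{equation}\label{system}
a_{\zb}=j/2,\qquad \nabla_{\zb}\,p=ar,\qquad \nabla_zr=-\bar ap,\qquad i\,d\gamma=\sigma j\,dz\wedge d\zb .
\end{equation}
Rotating the frame by an angle $t$ changes $(a,p,r,\gamma)$ into $(a,e^{-it}p,e^{-it}r,\gamma+dt)$. We call this a \emph{gauge change}. The form $a\,dz$ is gauge invariant, so $j\,dz\wedge d\zb$ is exact by \eqref{system}. Hence the bundle of frames along an $H$-surface has a connection with exact curvature, and is trivial even when $\Sigma$ is compact.

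We conclude that, for $\Sigma$ simply connected, $\cM(\Sigma;\kappa,\tau,H)$ is the set of solutions of \eqref{conf}, \eqref{system} modulo gauge changes.

\medskip
{\bf Step 2:} \emph{Extended frames.} Define
\begin{equation}\label{Omega}
\Omega=\tfrac12\qq{i\varpi_\zeta}{w_\zeta}.
\end{equation}
By \eqref{prod}, $d\Omega+\Omega\wedge\Omega=\frac12\qq{R_1}{R_2}$, where $R_1=i\,d\varpi_\zeta-\frac k2\,w_\zeta\wedge w_\zeta^*$ and $R_2=dw_\zeta+i\varpi_\zeta\wedge w_\zeta$. Since $w_\zeta\wedge w_\zeta^*=j\,dz\wedge d\zb$, we get
\begin{equation}\label{curv}
\begin{split}
R_1&=i\,d\gamma-\big[\sigma j+\zeta^2(a_{\zb}-j/2)+\zeta^{-2}(\bar a_z-j/2)\big]dz\wedge d\zb,\\
R_2&=\big[\zeta(ar-\nabla_{\zb}\,p)+\zeta^{-1}(\nabla_zr+\bar ap)\big]dz\wedge d\zb .
\end{split}
\end{equation}
So \eqref{system} holds if and only if $\Omega$ is flat for all $\zeta$. In that case $\Omega=F^{-1}dF$ for a map $F:\Sigma\to K_\sigma$, unique up to a constant left factor. A gauge change multiplies $F$ on the right by $\qq{e^{it/2}}0$. In matrix form,
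\begin{equation}\label{pencil}
\Omega=(\zeta^2\Phi+U_0)\,dz+(V_0+\zeta^{-2}\Psi)\,d\zb,
\end{equation}
where $\Phi,U_0,V_0,\Psi$ do not depend on $\zeta$. With $\gamma'=\gamma(\partial_z)$,
\begin{equation}\label{PhiU}
\Phi=\frac12\begin{pmatrix}a&p/m\\ m\bar r&-a\end{pmatrix},\qquad
U_0=\frac12\begin{pmatrix}i\gamma'&-mp\\ -\bar r/m&-i\gamma'\end{pmatrix}.
\end{equation}
Condition \eqref{conf} says that $\Phi$ is nilpotent and nowhere zero. Thus $F$ is admissible.

Conversely, let $F:\Sigma\to K_\sigma$ be admissible, and define $a,p,r$ from its matrix $\Phi$ by \eqref{PhiU}. We have $F^{-1}dF=\frac12\qq\alpha\beta$, with $\alpha^*=-\alpha$ because the trace vanishes. At $\zeta=\infty$,
$$\alpha=\zeta^2a\,dz+O(1),\qquad \beta=\zeta p\,dz+O(\zeta^{-1}),\qquad \beta^*=\zeta\bar r\,dz+O(\zeta^{-1}).$$
This forces $\beta=w_\zeta$ and $\alpha=i\varpi_\zeta$ for some real form $\gamma$. So $F$ comes from a solution of \eqref{conf}, \eqref{system}.

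\medskip
{\bf Step 3:} \emph{The Abresch--Rosenberg differential.} By \eqref{conf} we can write locally $p=s_1^2$, $\bar r=-s_2^2$, $a=s_1s_2$, with $s_1,s_2$ smooth. Let $W=s_2(s_1)_z-s_1(s_2)_z+i\gamma'a$. We have $2\Phi=ef$ with $e=(s_1,-ms_2)^t$ and $f=(s_2,s_1/m)$. So \eqref{defq2} and \eqref{PhiU} give
\begin{equation}\label{qW}
2q=W+\sigma a^2 .
\end{equation}
On the other hand, by \eqref{LC},
$$N=\frac{(-2s_1\bar s_2,\ |s_1|^2-|s_2|^2)}{|s_1|^2+|s_2|^2}.$$
Since $\zeta_1^2-2i\tau\zeta_1=1$, the values of $w$, $\bar w$, $\vartheta$ on $\overline\nabla_{\psi_z}\psi_z$ are
$$\zeta_1\big(p_z+(i\gamma'+a)p\big),\qquad \zeta_1\big((\bar r)_z-(i\gamma'+a)\bar r\big),\qquad \zeta_1a_z .$$
Taking the product with $N$ we obtain $\Pi=-\zeta_1(W+a^2)\,dz^2$. As $\kappa-4\tau^2=2\sigma-2$, it follows that
$$Q=-2\zeta_1^2(W+\sigma a^2)\,dz^2=-4\zeta_1^2\,q\,dz^2 .$$
This proves item (1) of Theorem \ref{main2}.

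\medskip
{\bf Step 4:} \emph{The factorization.} Fix $g\in G$, and consider the real vector space
$$Z_g=\{F\in\cQ_\sigma:\ g^{-1}F\text{ is holomorphic at }\infty\}.$$
Let $F=\qq AB\in Z_g$. The function $\det F=\det(g^{-1}F)$ is holomorphic at $\infty$ and invariant under $*$, so it is constant. Since $k(i)=2\sigma+2>0$, there is an arc of the unit circle on which $k>0$. On that arc the constant equals $|A|^2+k|B|^2$. So it is positive, unless $A$ and $B$ vanish on the arc and hence identically. Therefore every nonzero element of $Z_g$ has a positive multiple $F\in K_\sigma$, and then $F^{-1}g\in G_\infty$.

If $F'$ is another element of $Z_g$, then $F^{-1}F'=\qq CD$ is holomorphic at $\infty$. This means that $C$, $C^*$, $\zeta D$ and $\zeta D^*$ are bounded at $\infty$. So $C$ is constant and $D=0$. This proves the uniqueness claim, and that $\dim Z_g\leq2$.

We show next that $Z_g$ is the kernel of a Fredholm operator of index two. Fix $\rho>\max\{|m|,1/|m|\}$, so that $\rho>1$. Let $\cH$ be the space of even $2\times2$ matrix functions of class $L^2$ on the circle $|\zeta|=\rho$. Let $\cH_+$ be the closed span of the positive powers of $\zeta$ in $\cH$, and $\mathcal P$ the orthogonal projection onto $\cH_+$. Given $Y=(Y_{il})\in\cH_+$ and $c\in\C$, put
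$$B_1=\frac{Y_{12}-Y_{12}(m)}{m_1},\qquad B_2=\frac{Y_{21}-Y_{21}(1/m)}{m_2}.$$
These are odd holomorphic functions on $|\zeta|<\rho$. Define, on $1/\rho<|\zeta|<\rho$,
$$F(Y,c)=\qq{Y_{11}+c+Y_{22}^*}{B_1+B_2^*}.$$
Then
$$F(Y,c)-Y=\begin{pmatrix}c+Y_{22}^*&m_1B_2^*-Y_{12}(m)\\ m_2B_1^*-Y_{21}(1/m)&\bar c+Y_{11}^*\end{pmatrix}$$
is holomorphic on $1/\rho<|\zeta|\leq\infty$, and is bounded on compact subsets of that disk in terms of the norm of $(Y,c)$. Hence $\mathcal PF(Y,c)=Y$, and $(Y,c)\mapsto F(Y,c)-Y$ is a compact real linear operator into $\cH$. Consider
$$T_g:\cH_+\oplus\C\to\cH_+,\qquad T_g(Y,c)=\mathcal P\big(g^{-1}F(Y,c)\big).$$
This is a compact perturbation of $(Y,c)\mapsto\mathcal P(g^{-1}Y)$. A Toeplitz operator with a continuous invertible matrix symbol is Fredholm, and its index is minus the winding number of the determinant of the symbol; see \cite{BS}. We apply this to each column of $Y$. Since $\det g=1$, the operator $T_g$ has real index $2$.

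Let $T_g(Y,c)=0$. Then $F=F(Y,c)$ is the product of $g$ and a function with no positive Fourier modes. So the Laurent series of $F$ converges on all of $|\zeta|>1/\rho$. Write $F=\qq AB$. As $m_1,m_2$ do not vanish for $|\zeta|\geq\rho$, the four functions $A,A^*,B,B^*$ extend to $|\zeta|>1/\rho$. Thus $A$ and $B$ extend to $\C^*$, and $F\in Z_g$.

So $\ker T_g$ injects into $Z_g$. It follows that both spaces have dimension two, and that $T_g$ is onto. In particular, the factorization exists. The kernels of a smooth family of surjective Fredholm operators form a smooth vector bundle, so $(Y,c)$ can locally be chosen smoothly in the parameters. Then $F$ is smooth in the parameters on $1/\rho<|\zeta|<\rho$, and also on $|\zeta|>\rho$, where $F=g\,(g^{-1}F)$. By Cauchy's formula and the symmetry $*$, it is so on all of $\C^*$. This proves Theorem \ref{main2}.

\medskip
{\bf Step 5:} \emph{Proof of Theorem \ref{main1}.} Let $g$ be admissible, and let $b=b_0+\zeta^{-2}b_1+\cdots$ be a smooth map into $G_\infty$. Then $gb^{-1}$ is admissible, with
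$$\widetilde\Phi=b_0\Phi b_0^{-1},\qquad \widetilde U_0=b_0U_0b_0^{-1}-(b_0)_zb_0^{-1}+[b_1b_0^{-1},\widetilde\Phi].$$
Since $\Phi^2=0$, substitution in \eqref{defq} shows that $g$ and $gb^{-1}$ have the same $q$.

By Step 4, the possible factors $F$ of $g$ form a principal $\mathrm U(1)$-bundle over $\Sigma$. Its local sections are admissible maps into $K_\sigma$. Their forms $\gamma/2$ define a connection on it, with exact curvature by \eqref{system}. So the bundle is trivial, and we have proved:
\begin{equation}\label{key}
\parbox{0.82\textwidth}{\emph{Every admissible $g:\Sigma\to G$ is a product $Fb$, where $b$ takes values in $G_\infty$ and $F:\Sigma\to K_\sigma$ is admissible, with the same $q$ as $g$.}}
\end{equation}

Given an $H$-surface $\psi$, take an extended frame with $F(z_0)=I$. Apply \eqref{key} for $\sigma=1$ to write $F=\widehat Fb$ with $\widehat F(z_0)=I$. Let $\widehat\psi$ be the surface of mean curvature one in $\R^3$ with extended frame $\widehat F$. Another choice of $F$ has the form $D(z_0)^{-1}FD$ with $D:\Sigma\to\mathrm U(1)$, and leads to the same class $\widehat\psi$. Factoring $\widehat F$ with respect to $K_\sigma$ gives back $F$, and the same is true with the roles of $\sigma$ and $1$ exchanged. So $\psi\mapsto\widehat\psi$ is a bijection.

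Item (1) holds because $Q=-4\zeta_1^2q\,dz^2$ and $2\widehat\Pi=-4q\,dz^2$. Item (2) is clear from the construction. As $b(z_0)=I$, both surfaces have the same $\Phi$ at $z_0$, and so the same $a$. This gives item (3).

Finally, let $\sigma\geq1$. Then $m_2=-m_1^*$, so $F$ takes values in $\mathrm{SU}(2)$ for $|\zeta|=1$. The group $K_1$ consists of the elements of $G$ that are unitary on the circle and diagonal at $\zeta=1$. Hence we can take $b=F|_{\zeta=1}$, and $\Phi$, $\widehat\Phi$ have the same Hilbert--Schmidt norm. By \eqref{PhiU} and $|a|^2=|p||r|$, this says that $|\widehat p|+|\widehat r|=|p|/m+m|r|$. Since $(m^{-1}\pm m)^2=2\sigma\pm2$, we obtain item (4). \qed

\section{Geometric applications}

Throughout this section we assume \eqref{super}. The first application is a Weierstrass representation. Its data are those of a minimal immersion in $\R^3$.

\begin{corollary}\label{weier}
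Let $\Sigma$ be simply connected, and let $\eta$ be a nowhere zero holomorphic $1$-form on $\Sigma$ with values in the nilpotent $2\times2$ matrices. Solve $dg=\zeta^2g\eta$ with $g(z_0)=I$, and factor $g=Fb$. Then $F$ is the extended frame of an $H$-surface $\Sigma\to\E$, without singular points. Every $H$-surface arises in this way around each of its points.

Moreover, every holomorphic quadratic differential on the plane or the disk is the Abresch--Rosenberg differential of an $H$-surface.
\end{corollary}
\begin{proof}
The map $g$ is admissible, so the first claim follows from \eqref{key}.

Conversely, let $F$ be an extended frame with $F(z_0)=I$. Loops close to the identity have a Birkhoff factorization, which depends smoothly on the loop \cite[Chapter 8]{PrS}. So $F=gb$ near $z_0$, where $b\in G_\infty$ and $g\in G$ is holomorphic at $\zeta=0$, with value $I$ there. Then $g$ is admissible, and $g^{-1}dg$ is entire in $\zeta$ and vanishes at $\zeta=0$. Thus $g^{-1}dg=\zeta^2\eta$, with $\eta$ nilpotent, nowhere zero and of type $(1,0)$. Flatness gives $d\eta=0$.

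For the last claim take $\eta=\left(\begin{smallmatrix}-h&1\\-h^2&h\end{smallmatrix}\right)dz$ with $h$ holomorphic, for which $q=h'$.
\end{proof}

Next, the theorem of Abresch and Rosenberg \cite{AR1,AR2} becomes a consequence of Hopf's.

\begin{corollary}\label{AR}
Every immersed $H$-sphere is rotational, and every compact $H$-surface with $Q\equiv0$ is a sphere.
\end{corollary}
\begin{proof}
On an $H$-sphere $\psi$, choose as base point a zero of the tangent part of $\xi$. By Hopf's theorem, $\widehat\psi$ is a round sphere, and its normal at $z_0$ is vertical. Its rotations about the vertical axis define automorphisms $R_t$ of $\S^2$ that fix $z_0$, and $\widehat\psi\circ R_t$ is congruent to $\widehat\psi$. By Theorem \ref{main1}, $\psi\circ R_t$ is congruent to $\psi$. The congruence fixes $\psi(z_0)$ and turns the tangent plane by the angle $t$. So $\psi$ is rotational.

Let now $\psi$ be the universal cover of a compact $H$-surface with $Q\equiv0$. Then $\widehat\psi$ is totally umbilic, so it factors through a local biholomorphism $f$ into $\S^2$. By item (2) of Theorem \ref{main1}, $\psi=\psi_0\circ f$ for an $H$-sphere $\psi_0$. Since $\psi$ is complete, $f$ is a covering map, and hence a diffeomorphism.
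\end{proof}

In genus one we obtain the counterpart of the Pinkall--Sterling theorem. The argument follows \cite{PS,BFPP}.

\begin{corollary}\label{finite}
Every $H$-torus $\C/\Gamma\to\E$ is of finite type. That is, there is a traceless $\Gamma$-periodic map $X:\C\to\cQ_\sigma$, which is a Laurent polynomial in $\zeta$, such that
\begin{equation}\label{lax}
dX=[X,\Omega],
\end{equation}
and whose leading coefficient is a nonzero constant multiple of $\Phi$.
\end{corollary}

So $a,p,r$ are read off from $X$. In the gauge \eqref{gauge} below, \eqref{lax} is then a system of ordinary differential equations on a finite dimensional space.

\begin{proof}
The function $q$ is holomorphic by Theorem \ref{main1}, and so it is constant. It is not zero by Corollary \ref{AR}. The line bundle $\ker\Phi$ is isomorphic to $\C^2/\ker\Phi$, so it has degree zero and is trivial. Write $\Omega=U\,dz+V\,d\zb$. After a periodic unimodular change of frame, independent of $\zeta$, we have
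$$U=\begin{pmatrix}u_1&u_2\\ \zeta^2\phi+u_3&-u_1\end{pmatrix},\qquad \phi\,u_2=q .$$
The line spanned by $s=(1,h)^t$ is invariant under $\partial_z+U$ if and only if
$$h_z=u_2h^2+2u_1h-u_3-\zeta^2\phi .$$
This equation has a unique formal solution $h=\zeta\phi/\sqrt q+h_0+h_1\zeta^{-1}+\cdots$. Its coefficients are found recursively without integration, so they are periodic. By flatness, $\delta=\det(s,s_{\zb}+Vs)$ satisfies $\delta_z=2(u_1+u_2h)\delta$, and comparing leading terms gives $\delta=0$. So the formal lines defined by $h(\zeta)$ and $h(-\zeta)$ are parallel for $d+\Omega$. The endomorphism that acts on them as $\zeta$ and $-\zeta$ is a traceless periodic formal solution $X_\infty$ of \eqref{lax}, even in $\zeta$. We now return to the original frame.

Let $Y_n$ be the polynomial part of $\zeta^{2n}X_\infty$. By \eqref{pencil},
$$dY_n+[\Omega,Y_n]=S_n\,dz+\zeta^{-2}T_n\,d\zb,$$
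with $S_n,T_n$ independent of $\zeta$. Flatness implies that $(S_n,T_n)$ solves
$$S_{\zb}+[V_0,S]=[\Phi,T],\qquad T_z+[U_0,T]=[\Psi,S].$$
This system is elliptic, so its solutions on the torus form a finite dimensional space. For large $n$ the $Y_n$ have different degrees. Hence some nonzero linear combination $Y$ of them solves \eqref{lax}.

The off-diagonal entries of $kY$ are divisible by $m_1$ and $m_2$. So $kY=X'+iX''$ for unique traceless Laurent polynomials $X',X''$ in $\cQ_\sigma$. Both solve \eqref{lax}, because $\Omega$ takes values in $\cQ_\sigma$. Let $X$ be one that is not zero. By \eqref{lax}, its leading coefficient commutes with $\Phi$, so it equals $c\,\Phi$ for a function $c$. Both $c\,\Phi$ and $\Phi$ solve $Z_{\zb}=[Z,V_0]$. So $c$ is holomorphic, and thus constant.
\end{proof}

\section{The Hopf problem in genus one}

Wente's tori \cite{We} were written in terms of elliptic functions by Abresch \cite{Ab}, and all CMC tori of the space forms were described in \cite{PS,Bo}. For $\kappa>0$, the spaces $\E$ contain compact CMC surfaces of positive genus, even embedded ones; see for instance \cite{MT,LM}.

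For $\kappa\leq0$ the space $\E$ is diffeomorphic to $\R^3$, and the known results on compact CMC surfaces are rigidity theorems. Besides the classification of spheres, Alexandrov reflection shows that the embedded ones in $\H^2\times\R$ are spheres. Espinar and Mira \cite{EM} have recently proved the same for the stable ones in $\Nil$. We now show that, without such hypotheses, rigidity fails for every possible value of $H$.

\begin{theorem}\label{tori}
Let $\kappa\leq0$ and $(\kappa,\tau)\neq(0,0)$.

If $4H^2+\kappa>0$, then $\E$ contains infinitely many immersed tori of constant mean curvature $H$, distinct up to isometries, reparametrizations and finite coverings.

If $4H^2+\kappa\leq0$, it contains no compact immersed surface of constant mean curvature $H$.
\end{theorem}

\begin{proof}
The last claim is well known. A compact surface touches from inside the vertical cylinder over some circle of the base, and this cylinder has mean curvature greater than $\sqrt{-\kappa}/2$.

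Assume $4H^2+\kappa>0$. We may take $H>0$ and normalize as in \eqref{norm}, with $\zeta_1=e^{i\varphi_1}$ and $|\varphi_1|<\pi/2$. By \eqref{sigma}, $\sigma=\cos2\varphi_0$ with $0<\varphi_0<\pi/2$, and
$$k(e^{i\varphi})=4(\cos^2\varphi_0-\cos^2\varphi).$$
Since $k(\zeta_1)=\kappa\leq0$, we have $|\varphi_1|\leq\varphi_0$. The space is $\H^2\times\R$ if $\varphi_1=0$, and $\Nil$ if $|\varphi_1|=\varphi_0$.

The bijection of Theorem \ref{main1} does not preserve periods, so we cannot simply apply it to a Wente torus. We will solve \eqref{lax} directly, and then the period problem.

\medskip
{\bf Step 1:} \emph{Commuting flows.} Let $\cV\cong\C^5$ be the real vector space of matrices $X=\qq\alpha b$ with
$$\alpha=a\zeta^3+a_1\zeta-\bar a_1\zeta^{-1}-\bar a\zeta^{-3},\qquad b=p\zeta^2+b_0+r\zeta^{-2}.$$
Let $\Omega(X)$ be given by \eqref{family} and \eqref{Omega}, with these $a,p,r$ and with
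\begin{equation}\label{gauge}
i\gamma=-\sigma(a\,dz-\bar a\,d\zb).
\end{equation}
By \eqref{prod}, the equation $dX=[X,\Omega(X)]$ reads
\begin{equation}\label{ode}
\begin{gathered}
\alpha_z=\tfrac k2\big((p\bar b_0-\bar rb_0)\zeta+j\zeta^{-1}\big),\qquad \alpha_{\zb}=-(\alpha_z)^*,\\
b_z=\zeta p\alpha-(\zeta^2-\sigma)ab,\qquad b_{\zb}=\zeta^{-1}r\alpha+(\zeta^{-2}-\sigma)\bar ab .
\end{gathered}
\end{equation}
The terms in $\zeta^{\pm4}$ cancel, so \eqref{ode} defines two vector fields $\partial_x,\partial_y$ on $\cV$. The extreme coefficients of \eqref{ode} give
$$a_{\zb}=j/2,\qquad p_{\zb}=ar-\sigma\bar ap,\qquad r_z=\sigma ar-\bar ap,$$
which is \eqref{system} in the gauge \eqref{gauge}. Write $\Omega=\Omega_x\,dx+\Omega_y\,dy$. By \eqref{curv}, the function $\partial_x\Omega_y-\partial_y\Omega_x+[\Omega_x,\Omega_y]$ vanishes on $\cV$. Its commutator with $X$ is $[\partial_x,\partial_y]X$, by the Jacobi identity. So the two fields commute. They also commute with the circle action $b\mapsto e^{it}b$.

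These three flows act by conjugation, so they preserve $\det X=-\alpha^2+kbb^*$. This is an even, $*$-invariant Laurent polynomial of degree at most six. Its coefficient of $\zeta^6$ is $-(a^2+p\bar r)$.

\medskip
{\bf Step 2:} \emph{Double periodicity.} Let $\Delta=\Delta^*$ be an even Laurent polynomial of degree exactly four, positive on the unit circle, and with simple zeros. Assume that $\cN=\{X\in\cV:\det X=\Delta\}$ is not empty.

Every $X\in\cN$ satisfies \eqref{conf}. Indeed $a^2+p\bar r=0$, and if $p=r=0$ then $\det X$ would have degree at most two. Also, $X(\zeta)\neq0$ for all $\zeta\in\C^*$, because the zeros of $\Delta$ are simple. On an arc where $k>0$ we have $|\alpha|^2+k|b|^2=\Delta$, which bounds the coefficients of $X$. So $\cN$ is compact, and the three flows define an action of $\R^3$ on it.

This action is locally free. To see it, suppose that $Z=\Omega(X)(v)+t\qq i0$ commutes with $X$, for some $v\in\R^2$ and $t\in\R$. Then $Z=fX$ for a Laurent polynomial $f$, and $\det Z=f^2\Delta$. By \eqref{conf}, $\det Z$ only involves the powers $\zeta^{-2},1,\zeta^2$. Hence $f=0$. This gives $v=0$ and $t=0$.

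We claim that $\cN$ is a three-manifold. The map $\det$ goes from $\cV$ into a real vector space of dimension seven, so it suffices to check that it is a submersion along $\cN$. Its complexified differential is
$$(f_1,f_2,f_3)\mapsto-2\alpha f_1+kb^*f_2+kbf_3 .$$
We regard it as the map on global sections induced by a bundle map $\mathcal O(3)\oplus\mathcal O(2)^2\to\mathcal O(6)$ over the Riemann sphere with coordinate $\zeta^2$. The sections $\alpha,kb,kb^*$ have no common zero. At $0$ and $\infty$ this follows from \eqref{conf}. At the zeros of $k$, which lie on the unit circle, it follows from $\alpha^2=-\Delta\neq0$. Elsewhere it follows from $X(\zeta)\neq0$. So the bundle map is onto, and its kernel is $\mathcal O(n)\oplus\mathcal O(1-n)$ for some $n\geq1$. If $n\geq3$, then $\mathcal O(n)$ would lie in the summand $\mathcal O(3)$, and $\alpha$ would vanish identically. Thus $n\leq2$, the kernel has $H^1=0$, and the map on sections is onto. This proves the claim.

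It follows that all orbits in $\cN$ are open, and hence compact. So the stabilizer of a point $X_0\in\cN$ is a lattice of $\R^3$. It contains $(0,0,2\pi)$, so it projects onto a lattice $\Gamma\subset\C$. Let $X:\C\to\cN$ be the solution of \eqref{ode} with $X(0)=X_0$. It defines an $H$-surface $\psi:\C\to\E$, and for every $\omega\in\Gamma$ there is $D\in\mathrm U(1)$ with $X(z+\omega)=DX(z)D^{-1}$.

\medskip
{\bf Step 3:} \emph{The monodromy.} Let $F$ solve $dF=F\Omega$ with $F(0)=I$, so that $X=F^{-1}X_0F$. Fix $\omega\in\Gamma$. Then
\begin{equation}\label{mono}
F(z+\omega)D=MF(z),\qquad M=F(\omega)D\in K_\sigma,
\end{equation}
and $M$ commutes with $X_0$. So $M=C\,I+S\,X_0$, where $C=C^*$ is even, $S=S^*$ is odd, both are holomorphic on $\C^*$, and $C^2+\Delta S^2=1$. Write $C+iS\sqrt\Delta=e^{i\theta}$. On the unit circle, where we take $\sqrt\Delta>0$, this defines a smooth real function $\theta(\varphi)$, and
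\begin{equation}\label{odd}
\theta(\varphi+\pi)+\theta(\varphi)\in2\pi\Z .
\end{equation}
Let a dot denote $\partial/\partial\zeta$. Using $X_0^2=-\Delta I$ and $d(\dot FF^{-1})=F\dot\Omega F^{-1}$, we get
$$-2\sqrt\Delta\,\dot\theta=\tr(X_0\dot MM^{-1})=\int_0^\omega\tr(X\dot\Omega).$$
At $\infty$ we have $X=2\zeta^3\Phi+O(\zeta)$ and $\zeta\dot\Omega=2\zeta^2\Phi\,dz+O(\zeta^{-2})$. Since $\Phi^2=0$, and $\theta$ is real on the circle, we conclude that
\begin{equation}\label{dtheta}
d\theta=\frac{\beta(\zeta)}{\sqrt\Delta}\,\frac{d\zeta}{i\zeta},
\end{equation}
where $\beta=\beta^*$ is an odd Laurent polynomial of degree at most three. At the zeros of $\Delta$ we have $e^{i\theta}=\pm1$. Therefore, \emph{the integral of \eqref{dtheta} along any path in $\C^*$ that joins two zeros of $\Delta$ lies in $\pi\Z$.}

\medskip
{\bf Step 4:} \emph{The closing conditions.} The zeros $\pm\varphi_0$ of $k(e^{i\varphi})$ are simple. So every $f\in C^1[-\varphi_0,\varphi_0]$ has a unique decomposition
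$$f(\varphi)=c_0+c_1\sin2\varphi+k(e^{i\varphi})R(\varphi),$$
with $c_0,c_1\in\R$ and $R$ continuous. We define a bounded linear functional by
$$\cL f=c_1\cos\varphi_1+2R(\varphi_1)\sin\varphi_1 .$$
Assume that the entry $\alpha$ of $X_0$ satisfies $\alpha/i>0$ on the arc $|\varphi|\leq\varphi_0$. We claim that there is a fiber of $\E$, independent of $\omega$, with the following property:
\begin{equation}\label{screw}
\parbox{0.82\textwidth}{\emph{$\psi(z+\omega)$ is obtained from $\psi(z)$ by the rotation of angle $2\theta(\varphi_1)$ about that fiber, followed by the vertical translation of length $2\cL\theta$.}}
\end{equation}

Let $\zeta=e^{i\varphi}$ with $|\varphi|\leq\varphi_0$, so that $k\leq0$, and put $J=\qq i0$. The matrix $\sqrt\Delta\,I-JX_0$ has determinant $2\sqrt\Delta(\sqrt\Delta+\alpha/i)>0$. Let $F_0$ be its positive multiple of determinant one. Then $F_0X_0F_0^{-1}=\sqrt\Delta\,J$, and so $F_0MF_0^{-1}=\qq{e^{i\theta}}0$. Write $F_0F=\qq AB$. We have $|A|^2=1-k|B|^2\geq1$ and
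$$2\,dA=i\varpi_\zeta A-kB\bar w_\zeta,\qquad 2\,dB=Aw_\zeta-i\varpi_\zeta B .$$
Define
$$u=\frac{2B}{\bar A},\qquad \lambda=\frac1{1+k|u|^2/4}=|A|^2,\qquad \eta=\lambda\im(\bar u\,du).$$
The equations above give
\begin{equation}\label{sym}
\lambda\,du=e^{2i\arg A}\,w_\zeta,\qquad d\arg A=\tfrac12\varpi_\zeta+\tfrac14k\eta .
\end{equation}

The standard model of $\E$ has coordinates $(u,t)$ and metric $\lambda^2|du|^2+(dt-\tau\eta)^2$, with $\lambda,\eta$ as above for $k=\kappa$. In its standard frame, $w=\lambda\,du$ and $\varpi=-\kappa\eta/2$. So \eqref{sym} shows that, up to congruence,
$$\psi=(u,t),\qquad dt=\vartheta_\zeta+\tau\eta,\qquad\text{evaluated at }\zeta=\zeta_1,$$
the frame along $\psi$ being the standard one rotated by the angle $2\arg A$.

Write $D=\qq{e^{i\chi}}0$. By \eqref{mono},
$$A(z+\omega)=e^{i(\theta-\chi)}A(z),\qquad u(z+\omega)=e^{2i\theta}u(z).$$
This gives the rotation in \eqref{screw}, and shows that $dt$ is periodic. We now integrate along the segment from $0$ to $\omega$, and put $\int a\,dz=Z_1+iZ_2$. By \eqref{family} and \eqref{gauge},
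$$\int\varpi_\zeta=2Z_1\sin2\varphi-kZ_2,\qquad \int\vartheta_\zeta=2Z_1\cos\varphi-2Z_2\sin\varphi .$$
Everything is continuous in $\varphi$ on the closed arc. So \eqref{sym} yields
$$\theta(\varphi)=\text{const}+Z_1\sin2\varphi+kR(\varphi),\qquad R=\tfrac14\int\eta-\tfrac12Z_2 .$$
Since $\tau=\sin\varphi_1$, we get $\int dt=2Z_1\cos\varphi_1+4R(\varphi_1)\sin\varphi_1=2\cL\theta$. This proves \eqref{screw}.

We will need two values of $\cL$. For $f=\cos\varphi$ and $f=\sin\varphi$ we have, respectively,
$$c_1=0,\quad R=\frac{-1}{4(\cos\varphi_0+\cos\varphi)};\qquad c_1=\frac1{2\cos\varphi_0},\quad R=\frac{\sin\varphi}{4\cos\varphi_0(\cos\varphi_0+\cos\varphi)} .$$
Hence
\begin{equation}\label{nondeg}
\cos\varphi_1\,\cL(\sin)-\sin\varphi_1\,\cL(\cos)=\frac1{2\cos\varphi_0}\neq0 .
\end{equation}
For $v\in\C$ let $f_v(\varphi)=2\re(ive^{-i\varphi})$. By \eqref{nondeg}, the map $\Lambda(v)=(f_v(\varphi_1),\cL f_v)$ is a real linear isomorphism from $\C$ onto $\R^2$.

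\medskip
{\bf Step 5:} \emph{Solution of the period problem.} We start with some elliptic integrals on the curve $y^2=x^4-2cx^2+1$. For $c=\cos2t_0$ with $0<t_0<\pi/2$, let $\ell_1,\ell_2$ be the arcs $x=e^{it}$ given by $|t|\leq t_0$ and by $t_0\leq t\leq\pi-t_0$. Each of them joins two zeros of $y$. Put
$$\cK_n=\int_{\ell_n}\frac{dx}{iy}=\int_{\ell_n}\frac{dt}{\sqrt{2\cos2t-2c}},\qquad
\cE_n=\int_{\ell_n}\frac{dx}{ix^2y}=\int_{\ell_n}\frac{\cos2t\,dt}{\sqrt{2\cos2t-2c}} .$$
The square root is positive on $\ell_1$ and imaginary on $\ell_2$. Deforming the arcs, we extend these functions holomorphically to complex $c$ near $(-1,1)$.

We have $\cE_1>0$ for $c\geq0$, and $\cE_1\to-\infty$ as $c\to-1$. So $\cE_1$ has an isolated zero $c_*\in(-1,0)$. Clearly $\cK_1(c_*)\neq0$. Also $\cE_2(c_*)\neq0$, because $\cos2t\leq c_*<0$ on $\ell_2$. Therefore $\delta=\cE_1\cK_2-\cE_2\cK_1$ does not vanish near $c_*$.

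For $c\in\C$ close to $c_*$ and small $\ep\in\C^*$, define
$$\Delta=hh^*,\qquad h=1-2c\,\ep^2\zeta^{-2}+\ep^4\zeta^{-4}.$$
This $\Delta$ has degree four and simple zeros, and $\Delta=1+O(|\ep|^2)$ on the unit circle. Write the polynomials $\beta$ of Step 3 as
$$\beta=\ep^3v'\zeta^{-3}+\ep v\zeta^{-1}+\overline{\ep v}\,\zeta+\overline{\ep^3v'}\,\zeta^3,\qquad (v',v)\in\C^2 .$$
Let $I_n(\beta)$ be the integral of the right-hand side of \eqref{dtheta} along the path $\ep\ell_n$. In the variable $x=\zeta/\ep$ we have $h=y^2/x^4$, $h^*=1+O(|\ep|^4)$, and $\beta=v'x^{-3}+vx^{-1}+|\ep|^2\bar vx+|\ep|^6\bar v'x^3$. Taking $\sqrt\Delta=x^{-2}y\sqrt{h^*}$, we obtain
$$I_n(\beta)=\cE_nv'+\cK_nv+O\big(|\ep|^2(|v|+|v'|)\big).$$
So, for small $\ep$, the real linear map $\beta\mapsto(I_1,I_2)\in\C^2$ is an isomorphism. Let $\beta_1,\beta_2$ be the preimages of $(\pi,0)$ and $(0,\pi)$. Their coefficients $v'$ are bounded, and their coefficients $v$ differ by $O(|\ep|^2)$ from
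$$v_1(c)=-\pi\cE_2/\delta,\qquad v_2(c)=\pi\cE_1/\delta .$$

Let $\theta_n(\varphi)$ be the primitive of $\beta_n/\sqrt\Delta$ on the unit circle that satisfies $\theta_n(\varphi+\pi)=-\theta_n(\varphi)$. Then $\theta_n=f_{\ep v_n(c)}+O(|\ep|^3)$ in the $C^1$ norm, uniformly in $c$. Hence the continuous functions
$$\Theta_n(\ep,c)=\Lambda^{-1}\big(\theta_n(\varphi_1),\cL\theta_n\big)$$
satisfy $\Theta_n=\ep v_n(c)+O(|\ep|^3)$.

Let $v_*=\Lambda^{-1}(\pi,0)$ and $e_*=v_*/v_1(c_*)\neq0$. As the integer $L$ tends to infinity, the maps $(e,c)\mapsto L\,(\Theta_1,\Theta_2)(e/L,c)$ converge uniformly near $(e_*,c_*)$ to $(e\,v_1(c),e\,v_2(c))$. This limit is holomorphic, and $(e_*,c_*)$ is an isolated preimage of $(v_*,0)$. So its local degree there is positive. Consequently, for every large $L$ there are $\ep=O(1/L)$, $\ep\neq0$, and $c$ close to $c_*$ such that
\begin{equation}\label{solved}
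\theta_1(\varphi_1)=\pi/L,\qquad \theta_2(\varphi_1)=0,\qquad \cL\theta_1=\cL\theta_2=0 .
\end{equation}

\medskip
{\bf Step 6:} \emph{Conclusion.} For these values of $\ep$ and $c$ we still need an initial condition $X_0\in\cN$. Let $\mu$ be the real linear combination of $\cos\varphi$ and $\sin\varphi$ that agrees with $\sqrt\Delta$ at $\pm\varphi_0$, seen as a Laurent polynomial in $\zeta$. Then $\Delta-\mu^2$ vanishes at the four zeros of $k$, so
$$\Delta-\mu^2=k\,(e_0+e_1\zeta^2+\bar e_1\zeta^{-2}),\qquad e_0\in\R,\quad e_1=-\bar\ep^{\,4}.$$
As $L\to\infty$ we have $\mu\to\cos\varphi/\cos\varphi_0$, and thus $e_0\to1/(4\cos^2\varphi_0)$. So for large $L$ we can solve
$$p^2+|b_0|^2=e_0,\qquad p\,\bar b_0=e_1,$$
with $p$ real and $p\to1/(2\cos\varphi_0)$. The matrix $X_0=\qq{i\mu}{p\zeta^2+b_0}$ lies in $\cN$. Moreover $\mu>0$ for $|\varphi|\leq\varphi_0$, as required in Step 4.

Let $\psi$ and $\Gamma$ be given by Step 2, and let $\omega\in\Gamma$. By Step 3, the corresponding $\beta$ equals $n_1\beta_1+n_2\beta_2$ for some integers $n_1,n_2$. By \eqref{odd}, $\theta=n_0\pi+n_1\theta_1+n_2\theta_2$ with $n_0\in\Z$. By \eqref{screw} and \eqref{solved}, $\psi(z+\omega)$ is obtained from $\psi(z)$ by a rotation of angle $2\pi n_1/L$. So $\psi$ is periodic with respect to the lattice $L\Gamma$, and defines an immersed torus of constant mean curvature $H$.

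It remains to tell these tori apart. At $z=0$ we have $a=r=0$. There, \eqref{qW} and \eqref{ode} give $4q=-2a_z=p\,\bar b_0=e_1$, and the metric is $p^2|dz|^2$. As $q$ is constant, the minimum over the torus of the pointwise norm of $Q$ is positive. It is at most a constant times $|\ep|^4/p^2$, which tends to zero as $L\to\infty$. This minimum is unchanged by isometries, reparametrizations and finite coverings. So infinitely many of the tori are distinct.
\end{proof}

\begin{remark}
The idea of solving the period problem for CMC tori near a degenerate spectral curve goes back, in $\R^3$, to Ercolani, Kn\"orrer and Trubowitz \cite{EKT} and to Jaggy \cite{Ja}. Our argument is not a perturbation from $\R^3$: the constants $\kappa,\tau,H$ are fixed from the start. They enter the period problem only through $\varphi_1$ and the functional $\cL$, and \eqref{nondeg} holds for all of them.

The tori of Theorem \ref{tori} are only claimed to be immersed, and in $\H^2\times\R$ they must have self-intersections. The theorem does not decide whether compact \emph{embedded} CMC surfaces in $\Nil$ and $\widetilde{\mathrm{SL}}(2,\R)$ are spheres; see \cite{Bu} for the status of that problem.
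\end{remark}

\end{document}
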